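\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathsf K}
\newcommand{\TT}{\mathsf T}
\newcommand{\g}{\mathsf g}
\newcommand{\DD}{\mathcal D}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\gap}{gap}

\begin{document}
\title{Lyapunov exponent of the directed landscape in an arbitrary pinning potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
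We add a time-independent attractive potential $V$ to the directed landscape. We prove that the resulting Lyapunov exponent, or pinning free energy, lies between the top of the spectrum of $cV-|D|$ and that of $CV-|D|$. Here $|D|$ is the half-Laplacian and $c,C$ are universal constants; nothing is assumed about the shape of $V$. It follows that pinning at the KPZ fixed point is governed by logarithmic capacity. We deduce the weak coupling behavior for all power-law potentials, and a bound on the depinning threshold in the presence of a hard wall.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns a directed polymer in a random medium that is attracted by a static potential $V$. Its free energy solves the KPZ equation with a source,
\[
\partial_t\mathcal H=\tfrac12\partial_{xx}\mathcal H+\tfrac12(\partial_x\mathcal H)^2+V(x)+\xi .
\]
The depinning problem of Kardar \cite{Kar85} asks whether $V$ raises the growth rate of $\mathcal H$, and by how much. It is exactly solvable when the attraction sits on the boundary of a half-line. There the transition is understood \cite{BR01,IMS22}, and Lin \cite{Lin21} found all positive moment Lyapunov exponents at the critical point. No exact solution is known for a general $V$. Without noise, the growth rate is the top of the spectrum of $V+\frac12\partial_{xx}$. We identify the operator that takes over this role when the noise dominates.

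We work with the directed landscape $\LL(x,s;y,t)$, $s<t$, of \cite{DOV22}, which is the large scale limit of the KPZ equation \cite{Wu23}. A \emph{path} is a continuous function $\pi:[s,t]\to\R$. Its length is
\[
|\pi|=\inf_{s=t_0<\dots<t_k=t}\ \sum_{i}\LL(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i).
\]
A \emph{potential} is a bounded upper semicontinuous function $V:\R\to[0,\infty)$. The \emph{reward} of $\pi$ is $\langle V,\pi\rangle=\int V(\pi(t))\,dt$. For space-time points $p,q$, put
\[
\LL^V(p;q)=\max_{\pi:p\to q}\big(|\pi|+\langle V,\pi\rangle\big),\qquad
F(V)=\lim_{t\to\infty}\frac1t\,\E\,\LL^V(0,0;0,t).
\]
The limit exists by superadditivity. By Kingman's theorem it is also the almost sure growth rate along integer times. We call $F(V)$ the \emph{Lyapunov exponent}. It is convex and increasing in $V$, and $F(0)=0$.

\subsection{Main result and proof idea}
Let $|D|=(-\partial_{xx})^{1/2}$ and
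\[
\Lambda(V)=\sup\Big\{\int Vf^2-\langle f,|D|f\rangle:\ f\in H^{1/2}(\R),\ \|f\|_2=1\Big\}.
\]
Write $V(I)=\int_IV$. An interval $4^n[j,j+1]$ with $n,j\in\Z$ is called \emph{$4$-adic}. For $\ell$ a power of $4$, define the Carleson number
\[
\KK_\ell(V)=\sup_{|I|\le\ell}\ \frac1{V(I)}\sum_{J\subset I}V(J)^2,
\]
where $I$ and $J$ are $4$-adic and $0/0=0$.

\begin{theorem}\label{thm:main}
There are universal constants $0<c<C<\infty$ such that every potential $V$ satisfies the following.
\begin{enumerate}[label=(\roman*),leftmargin=24pt]
\item $\Lambda(cV)\le F(V)\le\Lambda(CV)$.
\item If $\KK_\ell(V)\le c$, then $F(V)\le1/\ell$. If $F(V)\le1/\ell$, then $\KK_\ell(V)\le C$.
\end{enumerate}
\end{theorem}

Let $\operatorname{Cap}$ be the capacity associated with $H^{1/2}(\R)$, which is of logarithmic type. Define $F_+(V)$ in the same way as $F(V)$, using paths from $(1,0)$ to $(1,t)$ that stay in $[0,\infty)$.

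\begin{cor}\label{cor}
\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=24pt]
\item Let $\mu$ be a finite measure with compact support, and let $\mu_\delta$ be its mollification at scale $\delta$. Then $\sup_{\delta>0}F(\lambda\mu_\delta)<\infty$ for some $\lambda>0$ if and only if there is $C_\mu$ with $\mu(E)\le C_\mu\operatorname{Cap}(E)$ for all compact $E$.
\item Let $V(x)=(1+|x|)^{-\alpha}$. As $\varepsilon\downarrow0$,
\[
F(\varepsilon V)\asymp\varepsilon^{\frac1{1-\alpha}}\ \ (0<\alpha<1),\qquad
-\log F(\varepsilon V)\asymp\varepsilon^{-\frac12}\ \ (\alpha=1),\qquad
-\log F(\varepsilon V)\asymp\varepsilon^{-1}\ \ (\alpha>1).
\]
The last estimate also holds for every compactly supported potential with $\int V>0$.
\item If $V$ vanishes on $(-\infty,d)$ with $d>0$, then $\Lambda(cV)-C/d\le F_+(V)\le\Lambda(CV)$.
\end{enumerate}
\end{cor}

By (ii) and (iii), a defect of fixed shape at a large distance $d$ from a hard wall pins the polymer once its strength exceeds a constant multiple of $1/\log d$.

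\begin{remark}
The results concern the directed landscape. We do not prove their analogues for lattice models or for the KPZ equation. We expect that on the half-line, for potentials reaching the wall, Theorem \ref{thm:main}(i) holds with $f$ supported in $[0,\infty)$. That statement is not proved here either.
\end{remark}

Here is the idea of the proof. A geodesic stays near an interval $I$ for a time $|I|^{3/2}$, during which it collects a reward of order $V(I)|I|^{1/2}$. Its length fluctuates by $|I|^{1/2}$, so $V(I)$ is the bare coupling at $I$. Let $G(I)$ be the effective coupling, which includes the optimization on smaller scales. With probability of order $G(I)$ there is a competing route whose length is close enough to optimal for the reward to decide between the two. This suggests
\begin{equation}\label{eq:rec}
G(I)\approx V(I)+\sum_{J\subset I}G(J)^2 .
\end{equation}
Such a recursion has a small solution precisely when the Carleson number is small. The same condition characterizes the trace inequality for $H^{1/2}$.

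We prove a version of each inequality in \eqref{eq:rec}. No logarithm can be lost, although rewards and near ties depend on the same randomness. For the upper bound, we locate the most atypical time window and use the Brownian profile on the side of a suitable time that does not contain this window. For the lower bound, we start from a configuration with an exact tie, insert a rewarding time slab into one of the two routes, and retune the tie by a shear that preserves the law of $\LL$.

\subsection{Previous results}
\subsubsection{A single defect line}
Renormalization arguments predict that a defect line of strength $\varepsilon$ always pins, with a free energy of the form $e^{-c/\varepsilon}$; see \cite{TL93,BK94,HN95} and \cite[Section 7.4]{PS02}. For last passage percolation, Basu, Sidoravicius and Sly \cite{BSS14} proved that the free energy is positive. Sarkar, Sly and Zhang \cite{SSZ21} proved that it is smaller than every power of $\varepsilon$, and noted that reaching $e^{-c/\varepsilon}$ would need further ideas. These are the closest earlier works, and we borrow from both. Accumulating gains from near ties over many scales is the strategy of \cite{BSS14}. The induction over scales for the time that near-geodesics spend on the defect, with tails obtained from independent time slabs, follows \cite{SSZ21}. We also use the Bessel--Brownian picture of a geodesic from \cite{DSV22}. Geodesic local times were constructed in \cite{GZ22}.

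\subsubsection{Walls and general potentials}
Beyond the one-point results on the solvable wall cited above, Dauvergne and Zhang \cite{DZ26} constructed the corresponding scaling limit. Long-range wall potentials were studied by scaling arguments in \cite{LF86}. We know of no earlier criterion for general potentials, nor of a comparison with the half-Laplacian. On the analytic side, testing conditions for trace inequalities are due to Kerman and Sawyer \cite{KS86}. Their link with quadratic equations like \eqref{eq:rec} is developed by Kalton and Verbitsky \cite{KV99}.

\medskip\noindent\textbf{Outline.}
Section \ref{sec:overview} lists the inputs and derives the results from Propositions \ref{prop:up} and \ref{prop:low}. Section \ref{sec:reward} contains two estimates on rewards. Sections \ref{sec:up} and \ref{sec:low} prove the two propositions. The appendices contain Brownian estimates and a separation lemma.

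\section{Proof of Theorem \ref{thm:main}: Reduction to two propositions}\label{sec:overview}
The constants $c,C$ may change from line to line and never depend on the potential. A family of random variables is \emph{tame} if its $q$-th moments are bounded for each $q$. Intervals are closed unless stated otherwise.

A \emph{landscape} is a continuous function $e(x,s;y,t)$ with $e(p;q)=\max_z[e(p;z,r)+e(z,r;q)]$ at each intermediate time $r$. Lengths are defined as for $\LL$. The \emph{deficit} of a path from $p$ to $q$ is $\df(\pi)=e(p;q)-|\pi|\ge0$, and a \emph{geodesic} is a path of deficit zero. Passing to a subpath does not increase the deficit. The \emph{size} of $e$ on a bounded time window $\TT$ is
\[
Y(\TT)=1\vee\sup_{x,y\in\R,\ s<t\text{ in }\TT}\frac{|e(x,s;y,t)+(x-y)^2/(t-s)|}{(1+|x|+|y|)^{1/4}} .
\]
Consider a path in $\TT$ with endpoints in a fixed bounded set, and let $R=1+\max|\pi(t)|$. Cutting the path where this maximum is attained gives
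\begin{equation}\label{eq:range}
R^2\le C\big(\df(\pi)+Y(\TT)R^{1/4}\big).
\end{equation}
Cutting at two times gives a H\"older bound in the same way. This yields a compactness principle.
\begin{enumerate}[label=(C),leftmargin=30pt]
\item If $e_m\to e$ locally uniformly with bounded sizes, then paths on a fixed time interval with bounded endpoints and $e_m$-deficits tending to zero have a subsequence converging uniformly to an $e$-geodesic.
\end{enumerate}

For a continuous piecewise linear function $a(t)$, the \emph{sheared} landscape $e^a$ is defined by
\begin{equation}\label{eq:shear}
|\pi+a|_{e^a}=|\pi|_e-2\int\dot a\,d\pi-\int\dot a^2\,dt .
\end{equation}
It is obtained by composing the usual shears on the linear pieces of $a$. On landscapes of bounded size, this map is continuous and keeps the size bounded. It changes nothing on a window where $a=0$.

We use the following known facts.
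\begin{enumerate}[label=(F\arabic*),leftmargin=30pt]
\item \cite{DOV22} The landscape $\LL$ is independent on time windows with disjoint interiors. Its law is invariant under translations, reflections, the shears \eqref{eq:shear}, and scaling space, time and length by $\ell,\ell^{3/2},\ell^{1/2}$. Fixed endpoints are a.s.\ joined by a unique geodesic. The size $Y(\TT)$ is tame \cite[Corollary 10.7]{DOV22}.
\item The profiles $\LL(p;\cdot,t)$ and $\LL(\cdot,t;q)$ are rescaled parabolic Airy processes. On an interval, given its values outside and the second line of the Airy line ensemble, such a profile is a Brownian bridge of variance $2$ conditioned to stay above that line \cite{CH14}. Its increments on a bounded interval have a bounded density with respect to Brownian motion of variance $2$ \cite[Theorem 1.1]{Dau-W}. The bound is uniform for bounded positions and for durations in a compact subset of $(0,\infty)$. (The density on $[0,T]$ given there is at most $Ce^{-c|f(T)|^{3/2}}$, which absorbs the drift caused by moving the interval.)
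\item \cite{Dau-N}, see also \cite{Bha24}. Almost surely, two points in the interior of any geodesic are joined by only one geodesic. A fixed point is a.s.\ not the common endpoint of two otherwise disjoint geodesics on the same time interval, because the set of such points has less than full dimension.
\end{enumerate}

For a window $\TT$ with dyadic endpoints, let $\Xi(\TT)$ be the least $b\in\{1,2,4,\dots\}$ with the following property. For every $R\in\{1,2,4,\dots\}$, any two paths $\TT\to[-R,R]$ that do not meet and have deficits at most $(bR)^{-10}$ are at distance at least $(bR)^{-10}$ at some time in $\TT\cap b^{-1}\Z$. The property then holds for all larger $b$. Appendix \ref{app:sep} proves the next lemma.

\begin{lemma}\label{lem:sep}
For $e=\LL$, the variable $\Xi(\TT)$ is tame.
\end{lemma}

Maximizers for $\LL^V$ exist by compactness and upper semicontinuity. We call them \emph{$V$-geodesics}; their subpaths are again $V$-geodesics. Put $\Delta^V=\LL^V-\LL\ge0$. If $W\le V$ and $\pi$ is a $W$-geodesic from $p$ to $q$, then
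\begin{equation}\label{eq:def}
\df(\pi)\le\langle W,\pi\rangle\le2\langle W,\pi\rangle-\df(\pi)\le\Delta^{2V}(p;q).
\end{equation}
By convexity in $\lambda$, for any choice of $\lambda W$-geodesics $\pi_\lambda$ from $p$ to $q$,
\begin{equation}\label{eq:lambda}
\Delta^W(p;q)=\int_0^1\langle W,\pi_\lambda\rangle\,d\lambda .
\end{equation}
Rescaling $[x,x+\ell]$ to $[0,1]$ turns $V$ into $V_{x,\ell}=\ell V(x+\ell\,\cdot)$. This preserves the masses of intervals, and it multiplies both $F$ and $\Lambda$ by $\ell$.

Let $\QQ_\kappa$ be the set of $(x,s;y,t)\in[-1/\kappa,1/\kappa]^4$ with $t-s\ge\kappa$. We call a potential supported in $[0,1]$ \emph{$\kappa$-small} if
\begin{equation}\label{eq:small}
\P\Big(\sup_{\QQ_\kappa}\Delta^{2V_{x,\ell}}>\kappa\Big)\le\kappa\qquad\text{for all }|x|\le1,\ 0<\ell\le1 .
\end{equation}

\begin{prop}\label{prop:up}
There is $c>0$ such that $\KK_1(V)\le c$ implies $F(V)\le1$.
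\end{prop}

\begin{prop}\label{prop:low}
There are $\kappa,C>0$ such that every $\kappa$-small potential satisfies $\KK_1(V)\le C$.
\end{prop}

We also need the dyadic Carleson embedding theorem. For a tree of nested sets and a measure $\mu$, it states that
\begin{equation}\label{eq:CET}
\sum_{J\subset I}\mu(J)^2\le A\mu(I)\ \text{ for all }I\quad\Longrightarrow\quad\sum_J\Big(\int_Jf\,d\mu\Big)^2\le4A\int f^2d\mu .
\end{equation}
It gives the following form of the theorem of \cite{KS86}.

\begin{lemma}\label{lem:trace}
The best constant $T(V)$ in $\int Vf^2\le T\langle f,(1+|D|)f\rangle$ satisfies $c\KK_1(V)\le T(V)\le C\KK_1(V)$.
\end{lemma}
\begin{proof}
The kernel of $(1+|D|)^{-1}$ is $\Gamma(x)=\frac1\pi\int_0^\infty\frac{te^{-t}}{t^2+x^2}dt$. It is comparable to $\log(2/|x|)$ for $|x|\le1$ and to $x^{-2}$ for $|x|\ge1$. Put $d\mu=Vdx$. By duality, $T(V)$ is the best constant in
\[
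\iint\Gamma(x-y)f(x)f(y)\,d\mu\,d\mu\le T\int f^2d\mu .
\]
With sums over $4$-adic $J$ of length at most $1$, we have a.e.
\[
c\sum_J\one_J(x)\one_J(y)\le\Gamma(x-y)\le C\sum_J\one_{3J}(x)\one_{3J}(y)+C(1+|x-y|)^{-2}.
\]
Taking $f=\one_I$ gives the lower bound. For the upper bound, the right side bounds the double integral by $C\sum_J(\int_J|f|d\mu)^2$, and \eqref{eq:CET} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (ii), scaling lets us take $\ell=1$. The first statement is Proposition \ref{prop:up}. For the second, suppose $F(V)\le1$. Restricting to a unit interval and translating, we may assume that $V$ is supported in $[0,1]$. Let $W=V_{x,\ell}$ with $\ell\le1$, and let $t=2/\kappa$. Joining $(0,-t)$ to $p$ and $q$ to $(0,t)$ gives
\begin{equation}\label{eq:join}
\sup_{\QQ_\kappa}\Delta^W\le\LL^W(0,-t;0,t)+C_\kappa Y([-t,t]).
\end{equation}
By superadditivity, the first term has mean at most $2tF(W)\le2t$. Convexity gives $\Delta^{2\lambda W}\le2\lambda\Delta^W$ for $\lambda\le\frac12$. Hence $\lambda V$ is $\kappa$-small for a universal $\lambda>0$, and Proposition \ref{prop:low} gives $\KK_1(V)\le C/\lambda$.

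For (i), note that $\Lambda(V)\le1$ if and only if $T(V)\le1$. By (ii) and Lemma \ref{lem:trace}, $\Lambda(CV)\le1$ implies $F(V)\le1$, which implies $\Lambda(cV)\le1$. By scaling, the same holds with any positive number in place of $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) By convexity and translation invariance, $\Lambda(\lambda\mu_\delta)$ is bounded in $\delta$ for some $\lambda>0$ if and only if $\int f^2d\mu\le C_\mu\|f\|^2_{H^{1/2}}$ for smooth $f$. This is equivalent to the capacity condition \cite[Theorem 7.2.1]{AH96}.

(ii) Up to constants, the supremum defining $\KK_{4^n}(V)$ is attained at $[0,4^n]$, and there the intervals $[0,4^j]$ dominate the sum. So $\KK_{4^n}(V)$ has order $4^{n(1-\alpha)}$, $n^2$ and $n$ in the three cases. It has order $n$ for compact support. Now apply Theorem \ref{thm:main}(ii).

(iii) The upper bound follows from $F_+\le F$. For the lower bound, by scaling it suffices to show that $F_+(V)\le1$ and $d\ge C$ imply $\KK_1(V)\le C$. Restrict $V$ to a unit interval $I$ and use \eqref{eq:join}. Each part of a maximizing path to the left of $I$ is an $\LL$-geodesic with endpoints near $I$. By \eqref{eq:range}, for large $d$ it avoids the wall with probability at least $1-\kappa/2$. On that event the first term in \eqref{eq:join} equals its half-line version, whose mean is at most $2t$. The half-line version is at least $-CY^2$, as one sees by concatenating $O(Y)$ short geodesics along a vertical line. Markov's inequality again shows that $\lambda V\one_I$, translated, is $\kappa$-small.
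\end{proof}

\section{Controlling the reward}\label{sec:reward}
For an interval $I$ and a time $s$, let
\[
X^V(I,s)=|I|^{-1/2}\sup\big\{\langle V\one_I,\pi\rangle:\ \pi\text{ a $V$-geodesic on a subinterval of }[s,s+|I|^{3/2}]\big\}.
\]
We omit $V$ when it is clear and $s$ when it is $0$. Let $\DD_k(I)$ be the division of $I$ into $4^k$ equal intervals. Then
\begin{equation}\label{eq:sub}
X(I)\le2^{-k}\sum_{0\le i<8^k}\ \sum_{J\in\DD_k(I)}X(J,i|J|^{3/2}),
\end{equation}
and the terms with different $i$ are independent. Put $S_k(I)=\sum_{J\in\DD_k(I)}\E X(J)$. We have $S_k\le4S_{k+1}$, and $\sum_{J\in\DD_k(I)}X(J)\le\|V\|_\infty|I|$.

\begin{lemma}\label{lem:mom}
For each $q\ge4$ there are $r$ and $C_q$ such that $\|X(I)\|_q\le C_q\sum_{i\ge1}2^{-i}S_{ir}(I)$.
\end{lemma}
\begin{proof}
Rosenthal's inequality for nonnegative variables, applied to \eqref{eq:sub}, gives
\[
\|X(I)\|_q\le C_q4^rS_r(I)+C_q2^{3r/q-r}\sum_{J\in\DD_r(I)}\|X(J)\|_q .
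\]
Choose $r$ so that the last coefficient is at most $\frac12$, and iterate. After $i$ steps the remainder is at most $2^{-i}\|V\|_\infty|I|$.
\end{proof}

Next we reduce the supremum defining $X$ to finitely many pairs of endpoints. A \emph{gate} $\g=(s,t,A,B,K)$ consists of dyadic times $s<t$, intervals $A,B$ with lengths in $(0,\frac12)$, and a number $K\ge1$. It is \emph{open} if $Y([s,t])\le K$. A path \emph{through} $\g$ is a path on $[s,t]$ that starts in $A$ and ends in $B$.

Divide $[s,t]$ into eight equal parts. The second and seventh are the \emph{margins}, and the middle four form the \emph{core}. Given $\eta$ and $M$, a path $[s,t]\to[-M,M]$ is \emph{captured} by $\g$ if, in each margin, it meets every path through $\g$ of deficit at most $\eta$. Let $\mathcal E$ be the event that all $V$-geodesics with endpoints in $\QQ_\eta$ have deficit at most $\eta$. For $I=[0,1]$, define
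\[
X_\g=\one\{\g\text{ open}\}\,\one_{\mathcal E}\,\sup\big\{\langle V\one_I,\pi|_{\rm core}\rangle:\ \pi\text{ a $V$-geodesic captured by }\g\big\},\qquad\sup\emptyset=0 .
\]

\begin{lemma}\label{lem:gates}
For each $\delta>0$ there are $k,\eta,M$ and a finite set $\Sigma$ of gates, with times in $[0,1]$ and endpoints in $\QQ_\eta$, such that every $V$ with $\P(\mathcal E^c)\le\eta$ satisfies
\[
\E X(I)\le\sum_{\g\in\Sigma}\E X_\g+\delta\|X(I)\|_4+\delta\sum_{J\in\DD_k(I)}\|X(J)\|_4,\qquad I=[0,1].
\]
\end{lemma}
\begin{proof}
Choose $k$ with $4\cdot2^{-k/4}\le\delta$ and put $\tau=8^{-k}$. Choose $K$ with $\P(Y([0,1])>K)\le\delta^2/3$. By \eqref{eq:range} there is $M$ such that, when $Y\le K$, paths with endpoints in $[0,1]^2$ and deficit at most $1$ stay in $[-M,M]$.

For $1\le i\le8^k-2$, let $s_i=(i-\frac12)\tau$ and $t_i=(i+\frac32)\tau$. The core of $[s_i,t_i]$ is the slab $[i\tau,(i+1)\tau]$. We claim that a.s.\ the following holds for all small $\eta$. Let $\pi:[(i-1)\tau,(i+2)\tau]\to[-M,M]$ and $\pi':[s_i,t_i]\to\R$ have deficits at most $\eta$ and be within $\eta$ of each other at $s_i$ and $t_i$. Then they meet in both margins.

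Otherwise, take counterexamples with $\eta\to0$. By (C), along a subsequence $\pi$ converges to a geodesic, and $\pi'$ converges to a geodesic between two of its interior points. By (F3) the limits agree on $[s_i,t_i]$. This contradicts the finiteness of $\Xi$ on the margins.

Fix a deterministic $\eta<\min(\tau,\delta^2/3,1/(M+2))$ for which this property has probability at least $1-\delta^2/3$. Let $\Sigma$ consist of the gates $(s_i,t_i,A,B,K)$, where $A,B$ belong to a cover of $[-M,M]$ by intervals of length $\eta$.

Outside an event of probability at most $\delta^2$, this property holds, $Y\le K$, and $\mathcal E$ occurs. The exceptional event contributes at most $\delta\|X(I)\|_4$. Off it, take a $V$-geodesic and trim it so that it starts and ends in $I$. Whenever its domain contains a slab and both neighboring slabs, it is captured by a gate with that slab as core. At most four other slabs contribute. By the inequality behind \eqref{eq:sub}, the largest possible contribution of four slabs has $L^4$ norm at most $4\cdot8^{k/4}2^{-k}\sum_J\|X(J)\|_4$.
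\end{proof}

\section{Excursions from a geodesic: Proof of Proposition \ref{prop:up}}\label{sec:up}
In this section $I,J$ are $4$-adic intervals of length at most $1$. Define
\[
V^*(J)=\int\Big(1+\frac{\operatorname{dist}(y,J)}{|J|}\Big)^{-2}V(y)\,dy,\qquad N(V)=\sup_J\frac{\E X(J)}{V^*(J)} .
\]
Directly from the definition,
\begin{equation}\label{eq:star}
\sum_{J\in\DD_k(I)}V^*(J)\le CV^*(I),\qquad V^*(J+j|J|)\le C(1+|j|)^2V^*(J),\qquad V^*(J)\le C\KK_1(V).
\end{equation}
So Lemma \ref{lem:mom} gives
\begin{equation}\label{eq:Xq}
\|X(J)\|_q\le C_qN(V)V^*(J).
\end{equation}
By Cauchy--Schwarz, $V^*(J)^2\le C\sum_j(1+|j|)^{-2}V(J+j|J|)^2$. Summing over $J$ and using the definition of $\KK_1$ on each unit interval, we get
\begin{equation}\label{eq:sq}
\sum_{J\cap[-M,M]\ne\emptyset}V^*(J)^2\le C_M\KK_1(V)V^*([0,1]).
\end{equation}

Fix a gate with times in $[0,1]$. Let $\sigma$ be the geodesic through it between fixed endpoints $p$ and $q$. An \emph{excursion} is a $V$-geodesic $[u,v]\to[-M,M]$ that agrees with $\sigma$ at $u$ and $v$ and nowhere else, where $[u,v]$ lies in the union of the core and the margins. If $\sigma$ stays in $[-M,M]$, let $\mathcal R$ be the supremum of the total reward of families of excursions with disjoint time interiors. Otherwise put $\mathcal R=0$.

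\begin{lemma}\label{lem:exc}
If $N(V)\KK_1(V)\le1$, then $\E\mathcal R\le CN(V)^2\sum_{J\cap[-M,M]\ne\emptyset}V^*(J)^2$. The constant depends only on $M$ and the gate.
\end{lemma}
\begin{proof}
\emph{Step 1: Blocks.} Fix $A\ge4$ so that $1/A$ is less than half the length of a margin. To an excursion on $[u,v]$ assign the following data:
\begin{itemize}[leftmargin=20pt]
\item the integer $n$ with $A8^{-n}\le v-u<8A\,8^{-n}$;
\item the smallest union of windows $8^{-n}[i,i+1]$ containing $[u,v]$, called its \emph{block};
\item an interval $J$ of length $\ell=4^{-n}$ containing the position of $\sigma$ at the start of the block.
\end{itemize}
At least two windows of the block lie in $(u,v)$. Excursions with disjoint time interiors have different blocks, and there are at most $C8^n$ blocks for each $n$. So it suffices to show that the largest reward of an excursion with given block and given $J$ has mean at most $C\ell^{3/2}\nu^2$, where $\nu=N(V)V^*(J)$.

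Rescale so that $J=[0,1]$ and the block is $[0,m]$, with $m\le8A+2$. All relevant paths stay in $[-H,H]$, where $H=(2M+1)/\ell$. We must bound the mean by $C\nu^2/H$. For $t\in[0,m]$, let $h_t^-$ and $h_t^+$ be the profiles $\LL(p;\cdot,t)$ and $\LL(\cdot,t;q)$, normalized to vanish at $0$. By (F2), on $[-H,H]$ each has density at most $C$ with respect to two-sided Brownian motion.

\smallskip\emph{Step 2: One parameter controls the block.} For $1\le i\le m$ let $\TT_i=[i-1,i]$ and $X_{ij}=X([j,j+1],i-1)$. Put
\[
B_i=Y(\TT_i)+\Xi(\TT_i)+\sup_j\frac{X_{ij}}{(1+|j|)^{1/2}}+\sup_j\frac{X_{ij}}{\nu(1+|j|)^3},\qquad
B_{m+1}=\sup_{|y|\le H}\frac{|h^+_m(y)|}{1+|y|}.
\]
For $i\le m$, the variable $B_i$ depends only on $\TT_i$. It is tame by \eqref{eq:star}, \eqref{eq:Xq} and Lemma \ref{lem:sep}. Let $b$ be a power of two with $b/2\le\max_iB_i\le b$.

Let $\pi$ be an excursion with our data. Let $\tilde\pi$ be $\sigma|_{[0,m]}$ with $\pi$ inserted, and put $R=1+\max|\tilde\pi(t)|$. Optimality of $\sigma$ gives
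\[
|\tilde\pi|+\df(\pi)+h_m^+(\sigma(m))\ge\LL(\sigma(0),0;0,m)\ge-Cb .
\]
Here $|\tilde\pi|\le-cR^2+CbR^{1/4}$, $\df(\pi)\le\langle V,\pi\rangle\le CbR^{3/2}$, and $h^+_m(\sigma(m))\le bR$. Hence $R\le Cb^2$. The same bound holds for $\sigma$. The last term of $B_i$ now gives $\langle V,\pi\rangle\le C\nu bR^4$. Thus there is $\beta=Cb^C$ such that:
\begin{itemize}[leftmargin=20pt]
\item both paths stay in $[-\beta,\beta]$, and $\df(\pi)\le\langle V,\pi\rangle\le\nu\beta$;
\item if $\nu\beta^2\le1$, each window inside $(u,v)$ contains a time $t\in b^{-1}\Z$ with $|\pi(t)-\sigma(t)|\ge1/\beta$.
\end{itemize}
It is therefore enough to prove that, for every $k$,
\begin{equation}\label{eq:goal}
\P\big(b/2\le\max_iB_i\le b\text{ and such an excursion exists}\big)\le C_k\,\nu\,b^{-k}/H .
\end{equation}

\smallskip\emph{Step 3: The cost of passing near $J$.} Fix $i$ with $B_i\ge b/2$. Fix also a time $t\in b^{-1}\Z$ in a window inside $(u,v)$ other than $\TT_i$. There are at most $Cb$ choices, over which we take a union bound. Suppose first that $t$ comes after $\TT_i$. Define
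\[
\Phi(z)=\max_{|x|\le H}\big[h^-_0(x)+\LL(x,0;z,t)\big]+h_t^+(z),\qquad|z|\le H .
\]
Then $\sigma(t)$ maximizes $\Phi$, and $\Phi(\pi(t))\ge\max\Phi-\nu\beta$. The profiles $h_0^-$, $h_t^+$ and the landscape on $[0,t]$ are independent, and $B_i$ depends only on the last of these. At the cost of a constant factor, we treat both profiles as Brownian motions. We claim that
\begin{equation}\label{eq:pass}
\P\Big(B_i\ge b/2,\ \max\Phi\le\max_{[-\beta,\beta]}\Phi+1\Big)\le C_kb^{-k}/H .
\end{equation}

Let $z_0$ maximize $h_0^-+h_t^+$ on $[-H,H]$, and put
\[
O=\sup_{|x|\le H}\frac{|h_0^-(x)|+|h_t^+(x)|}{1+|x|},\qquad
\Theta=\max\big(O,\ Y([0,t]),\ |\LL(z_0,0;z_0,t)|,\ B_i\big).
\]
On the event in \eqref{eq:pass} we have $\Theta\ge b/2$, and
\[
\max(h_0^-+h_t^+)\le\Phi(z_0)+\Theta\le C(\Theta+\beta)^2\le C\Theta^C .
\]
Given the two profiles, the last three entries of $\Theta$ are tame. Lemma \ref{lem:arms} treats the entry $O$ and bounds the probability that the maximum is small. Together they give
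\[
\P\big(\Theta\ge w,\ \max(h_0^-+h_t^+)\le C(2w)^C\big)\le C_kw^{-k}/H .
\]
Summing over dyadic $w\ge b/2$ proves \eqref{eq:pass}.

\smallskip\emph{Step 4: The cost of a near tie.} If $\nu\beta^2>1$, then \eqref{eq:pass} already gives \eqref{eq:goal}. Otherwise choose $t$ as in Step 2. An interval $[x_1,x_2]$ of the grid $(2\beta)^{-1}\Z$ then lies between $\pi(t)$ and $\sigma(t)$. There are at most $C\beta^2$ choices for it. Let $\Phi_1$ and $\Phi_2$ be the maxima of $\Phi$ on $[-H,x_1]$ and $[x_2,H]$. We have $|\Phi_1-\Phi_2|\le\nu\beta$, and the event
\[
\mathcal T=\Big\{\Phi_1\le\max_{[-\beta,x_1]}\Phi+1,\quad\Phi_2\le\max_{[x_2,\beta]}\Phi+1,\quad B_i\ge b/2\Big\}
\]
occurs. Condition on everything except the Gaussian increment $\zeta=h_t^+(x_2)-h^+_t(x_1)$, keeping the increments of $h_t^+$ on either side fixed. This determines $\mathcal T$, while $\Phi_2-\Phi_1$ equals $\zeta$ plus a constant. The probability of both events is thus at most $C\nu\beta^{3/2}\P(\mathcal T)$. Since $\mathcal T$ is contained in the event of \eqref{eq:pass}, we obtain \eqref{eq:goal}.

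If $t$ comes before $\TT_i$, or if $i=m+1$, reverse time in Steps 3 and 4. That is, use $h_t^-$, $h_m^+$ and the landscape on $[t,m]$, and take $\zeta$ from $h_t^-$. When $i=m+1$ we have $B_i\le O$, so $B_i$ can be dropped from $\Theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:up}]
We first show that there are universal $c_1,N_1$ such that
\begin{equation}\label{eq:boot}
N(V)\KK_1(V)\le c_1\quad\Longrightarrow\quad N(V)\le N_1 .
\end{equation}
Write $N=N(V)$. By rescaling, it suffices to bound $\E X(I)/V^*(I)$ for $I=[0,1]$. Apply Lemma \ref{lem:gates} with $\delta$ so small that its error terms are at most $\frac14NV^*(I)$. This is possible by \eqref{eq:star} and \eqref{eq:Xq}.

To check the hypothesis of that lemma, consider a $V$-geodesic with endpoints in $\QQ_\eta$ and range $R$. By \eqref{eq:Xq}, its reward is at most $c_1BR^{3/2}$ for a tame $B$. By \eqref{eq:range} and \eqref{eq:def}, its deficit is then at most $c_1$ times a tame variable. So $\P(\mathcal E^c)\le\eta$ if $c_1$ is small.

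A captured path meets $\sigma$ in both margins. Between the meetings it follows $\sigma$ except for excursions. After enlarging $M$ so that $\sigma$ stays in $[-M,M]$ when the gate is open, we get $X_\g\le\langle V\one_I,\sigma|_{\rm core}\rangle+\mathcal R$. On the core, $\sigma(t)$ has a bounded density on $I$, by (F2) and the arcsine law. Lemma \ref{lem:exc} and \eqref{eq:sq} now give $N\le\frac14N+C+Cc_1N$. This proves \eqref{eq:boot} for small $c_1$.

Now let $\KK_1(V)$ be small. Adding a small positive constant to $V$ keeps it small and increases $F$, so assume $\inf V>0$. Let $V_n=V_{0,4^{-n}}$. Then $N(V_n)\le\|V\|_\infty/\inf V$ and $\KK_1(V_n)\to0$, so $N(V_n)\le N_1$ for large $n$. Moreover $N(V_{n-1})\le CN(V_n)$, by $S_0\le4S_1$ and \eqref{eq:star}. If $CN_1\KK_1(V)\le c_1$, downward induction with \eqref{eq:boot} gives $N(V)\le N_1$.

It remains to bound $F$. For integers $k,x$, let $\zeta_k(x)$ be the positive part of the supremum of
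\[
|\pi|+\langle V,\pi\rangle+|\pi(k+1)-x|+1
\]
over $V$-geodesics on $[k,k+1]$ that start in $[x,x+1]$. With $R=1+\max|\pi(t)-x|$, this expression is at most $-cR^2+BR^{3/2}$ for a tame $B$. So the variables $\zeta_k(x)$ are tame, and they are independent for different $k$. We have
\[
\LL^V(0,0;0,n)\le\max_{x_0=0,\,x_k\in\Z}\sum_{k<n}\big(\zeta_k(x_k)-|x_{k+1}-x_k|\big)\le n+\sum_{j\ge1}U_j,
\]
where $U_j$ is the maximum of $\sum_{k<n}(2^j\one\{\zeta_k(x_k)>2^{j-1}\}-2^{-j}|x_{k+1}-x_k|)$. Let $p_j=\sup_x\P(\zeta_0(x)>2^{j-1})$. Summing over the times and positions at which the indicator equals one gives
\[
\E e^{2^{-j}U_j}\le\Big(1+e\,p_j\sum_{d\in\Z}e^{-4^{-j}|d|}\Big)^n\le e^{Cn4^jp_j}.
\]
Hence $\E U_j\le Cn8^jp_j$, and $F(V)\le C$. By convexity, $F(V/C)\le1$.
\end{proof}

\section{Gain from near ties: Proof of Proposition \ref{prop:low}}\label{sec:low}
\subsection{Steering a geodesic}
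A \emph{copy} of a gate at scale $\ell$ and position $w$ is its image under the scaling that maps $[0,1]$ to $[w,w+\ell]$, followed by a time translation. Openness is defined in the rescaled coordinates. A pair of functions $(h^-,h^+)$ \emph{steers into} a gate $(s,t,A,B,K)$ if, for every landscape $e$ in which the gate is open, all maximizers of $h^-(x)+e(x,s;y,t)+h^+(y)$ lie in $A\times B$. Since $|A|<\frac12$, a pair cannot steer into two copies of the same gate and scale whose positions differ by at least $\ell/2$.

\begin{lemma}\label{lem:steer}
Let $h^-,h^+$ be independent profiles as in (F2), with bounded positions and with durations in a fixed compact subset of $(0,\infty)$. For each gate and each $\delta>0$ there are $c,C,M,\ell_0>0$ with the following property. If $\ell\le\ell_0$, $w_0\in\R$, and $\psi=\psi(h^-,h^+)\in[0,1]$ is $a$-Lipschitz for the uniform norm, then
\[
\sum_{w\in w_0+\ell\Z,\ |w|\le M}\E\big[\psi;\ (h^-,h^+)\text{ steers into the copy at }(w,\ell)\big]\ge c\big(\E\psi-\delta-Ca\sqrt\ell\big).
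\]
\end{lemma}
\begin{proof}
Let $z$ maximize $h^-+h^+$. Apply Lemma \ref{lem:tight}, with $\tau$ the duration of the gate and $K$ large enough for the gate. Let $\mathcal T_w$ be the event that $z\in[w,w+\ell)$ and that both variables in that lemma are at most $M$. For large $M$ and small $\ell$, we have $\sum_{|w|\le M}\P(\mathcal T_w)\ge1-\delta$.

Let $\phi^-,\phi^+\ge0$ be tent functions of height $T\sqrt\ell$ supported on the copies of $A$ and $B$. Add them to $h^-$ and $h^+$, and measure values in units of $\sqrt\ell$ relative to $h^-(z)+h^+(z)$. On $\mathcal T_w$, for any landscape in which the copy is open, the value at the two peaks is at least $2T-C(M)$. Outside the copy of $A\times B$ it is at most $T+M$. So the modified pair steers if $T$ is a large constant.

Adding a nonnegative function preserves the constraint in the Gibbs property (F2). The Cameron--Martin formula therefore gives, for $\Psi\ge0$,
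\[
\E\Psi(h^\pm)\ge\E\Big[\Psi(h^\pm+\phi^\pm)\exp\Big(-\tfrac12\int(\phi^\pm)'dh^\pm-\tfrac14\int|(\phi^\pm)'|^2\Big)\Big].
\]
On $\mathcal T_w$ the exponentials are at least $c$. The modification changes $\psi$ by at most $Ca\sqrt\ell$. Summing over $w$ proves the lemma.
\end{proof}

Let $\gamma$ be the geodesic from $(x,0)$ to $(x,1)$, where $x$ is independent of $\LL$ and uniform on a large interval. Consider a copy of a gate at scale $\ell\le\ell_0$ and position $|w|\le1$, with times $[s,t]\subset[\frac14,\frac34]$. We say that $\gamma$ \emph{is steered} into it if $(\LL(x,0;\cdot,s),\LL(\cdot,t;x,1))$ steers into it. This event is independent of the landscape on $[s,t]$. Take $\psi=1$ in Lemma \ref{lem:steer} and integrate over $w_0\in[0,\ell]$. Translation invariance gives
\begin{equation}\label{eq:steer}
\P(\gamma\text{ is steered into the copy})\ge c\ell .
\end{equation}
We only use finitely many gates at a time, and we choose the range of $x$ and the constants to suit all of them.

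\subsection{The effective coupling}
From now on $V$ is $\kappa$-small, where the universal constant $\kappa$ will be decreased finitely many times. For an interval $I$, define
\[
G(I)=|I|^{-1/2}\,\E\sup\big\{\Delta^{V\one_I}(p;q):\ p,q\in\R\times[0,|I|^{3/2}]\big\}.
\]
For a potential $W$, an interval $J$ and a gate $\g$, take the copy of $\g$ given by the map $[0,1]\to J$. If this copy is open, let $Z^W_\g(J)$ be $|J|^{-1/2}$ times the infimum of $\Delta^W$ over its pairs of endpoints. Otherwise let $Z^W_\g(J)=0$.

\begin{lemma}\label{lem:G}
The following hold for intervals $I$ of length at most $1$.
\begin{enumerate}[label=(\alph*),leftmargin=24pt]
\item If $\theta>0$ and the $\theta|I_i|$-neighborhoods of intervals $I_i\subset I$ are pairwise disjoint, then $\sum_iG(I_i)\le C_\theta G(I)$.
\item There are $c_0>0$ and a finite set $\Sigma$ of gates such that, for each $I$, some $\g\in\Sigma$ satisfies
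\[
\P\big(Z_\g^{V\one_I}(I)\ge c_0G(I)\big)\ge c_0 .
\]
\item $cV(I)\le G(I)\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W=V\one_I$ and $\bar S_n(I)=\int_0^1S_n^{\lambda W}(I)\,\frac{d\lambda}\lambda$. By \eqref{eq:lambda}, $G(I)\le\bar S_0(I)$. Also $\bar S_n\le4\bar S_{n+1}$ and $\sup_n\bar S_n<\infty$.

By \eqref{eq:def} and \eqref{eq:small}, Lemma \ref{lem:gates} applies to $\lambda W$ on every $J\in\DD_n(I)$ that meets $[0,1]$. On $\mathcal E$, a $\lambda W$-geodesic between any given endpoints of a gate meets each captured $\lambda W$-geodesic in both margins. Exchanging the parts between the meetings gives another $\lambda W$-geodesic with the given endpoints. So \eqref{eq:lambda} shows that $\int_0^1X^{\lambda W}_\g\frac{d\lambda}\lambda\le Z^W_\g(J)$. Together with Lemma \ref{lem:mom}, this gives
\begin{equation}\label{eq:Sn}
\bar S_n(I)\le\sum_{J\in\DD_n(I)}\ \sum_{\g\in\Sigma(\delta)}\E Z^W_\g(J)+C_2\delta\sup_{m\ge n}\bar S_m(I),
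\end{equation}
with $C_2$ universal.

(a) Rescale so that $I=[0,1]$, and take $\delta=1/(4C_2)$. Let $n_0=n_0(\theta)$ be large. For each $i$, choose $n_i\ge n_0$ with $\bar S_{n_i}(I_i)\ge\frac12\sup_{m\ge n_0}\bar S_m(I_i)$. By \eqref{eq:Sn} and $\bar S_n\le4\bar S_{n+1}$, there is a gate $\g_i$ with
\[
\sum_{J\in\DD_{n_i}(I_i)}\E Z^{V\one_{I_i}}_{\g_i}(J)\ge c_\theta\sup_m\bar S_m(I_i).
\]
For each such $J$, place a copy of $\g_i$ in each of the consecutive time windows of length $|J|^{3/2}$ in $[\frac14,\frac34]$. Call a copy \emph{used} if it is open and $\gamma$ is steered into it.

During a used copy, $\gamma$ stays within $C|J|\le\theta|I_i|$ of $I_i$, by \eqref{eq:range}. Hence used copies with different $i$ have disjoint time intervals. For the same $i$ and the same window, at most one copy is used. Along $\gamma$, the function $\Delta^W$ is nonnegative and superadditive in time. It follows from \eqref{eq:steer} that
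\[
G(I)\ge c\sum_i\sum_J|J|^{-3/2}\cdot|J|\cdot|J|^{1/2}\,\E Z_{\g_i}^{V\one_{I_i}}(J)\ge c_\theta\sum_i\sup_m\bar S_m(I_i).
\]
This proves (a).

(b) With the single interval $I_1=I$, the last display gives $\sup_m\bar S_m(I)\le C_3G(I)$. Apply \eqref{eq:Sn} with $n=0$ and $\delta=1/(2C_2C_3)$. Then some gate satisfies $\E Z^W_\g(I)\ge cG(I)$. By \eqref{eq:lambda} and Lemma \ref{lem:mom}, $\|Z^W_\g(I)\|_4\le CG(I)$. The Paley--Zygmund inequality gives (b).

(c) For $I=[0,1]$ we have $G(I)\ge\E\langle W,\gamma\rangle\ge cV(I)$, by averaging over the starting point of $\gamma$. For small $\kappa$, (b) and \eqref{eq:small} give $c_0G(I)\le\kappa\le c_0$.
\end{proof}

\subsection{Producing a near tie}
We first find a deterministic landscape with an exact tie that $\LL$ can approximate.

\begin{lemma}\label{lem:tie}
There are a landscape $e_*$ on the time interval $[-2,2]$ and points $P,Q$ at times $-1,1$ with the following properties.
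\begin{enumerate}[label=(\alph*),leftmargin=24pt]
\item There are exactly two geodesics $\gamma_1,\gamma_2$ from $P$ to $Q$. For some $-1<u<0<v<1$, they satisfy $\gamma_1<\gamma_2$ on $(u,v)$ and agree elsewhere.
\item $\min_{[u,v]}\gamma_1<\min_{[u,v]}\gamma_2$.
\item Given finitely many dyadic windows $\TT$ not containing $0$, there is $K$ such that, for every locally uniform neighborhood $\mathcal U$ of $e_*$, the following event has positive probability: $\LL\in\mathcal U$, $Y([-2,2])\le K$, and $\Xi(\TT)\le K$ for all these windows.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a typical sample of $\LL$, with $P=(0,-1)$ and $Q=(0,1)$. Let $\Phi(z)=\LL(P;z,0)+\LL(z,0;Q)$. In the interior of a bounded interval, the concave majorant of Brownian motion has locally finitely many vertices and touches the path only at those vertices \cite{Gro83,PR12}. By (F2) and parabolic decay, the same holds for $\Phi$. Choose adjacent vertices $z_1<z_2$, and choose $\theta$ so that they are the maximizers of $\Phi(z)+2\theta z$.

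By \eqref{eq:shear}, shearing by $a(t)=\theta\max(t,0)$ adds $2\theta\pi(0)$ and a constant to the length of a path from $P$ to $Q$. Each $z_i$ is the unique maximizer for an open interval of values of $\theta$, hence for a rational value. By (F1) for that shear, the geodesics from $P$ to $(z_i,0)$ and from $(z_i,0)$ to $Q$ are unique. With (F3), this shows that the sample sheared with our $\theta$ satisfies (a).

Apply a linear shear so that $\gamma_1(u)=\gamma_1(v)$. Since $\gamma_1<\gamma_2$ on $(u,v)$, either $\gamma_1$ goes to the left of this value or $\gamma_2$ goes to the right of it. After a reflection, assume the former. Then (b) holds.

For (c), there are countably many events of the form $\{Y\le K,\ \Xi(\TT)\le K\text{ for all listed }\TT\}$ with $K$ an integer. A typical sample lies in the support of the law of $\LL$ restricted to each of these events that contains it. Our transformations, now with fixed parameters, preserve the law of $\LL$ and are continuous at bounded size. They keep $Y$ bounded, and they keep $\Xi(\TT)$ bounded because the shear is linear on $\TT$. This proves (c).
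\end{proof}

For a geodesic $\gamma$, write $\Delta[s,t]=\Delta^V(\gamma(s),s;\gamma(t),t)$. The next lemma is stated for a rescaled potential.

\begin{lemma}\label{lem:gain}
Fix a gate $\g$ and $c_0>0$. There are a gate $\g'$, dyadic times $s_-<s_0<s_+$ in its time interval, and, for every large $M$, constants $c,\eta,\kappa>0$ with the following property. Let $V$ be a potential and $0<g\le1$, and suppose that
\[
\P\big(Z^V_\g([0,1])\ge g\big)\ge c_0,\qquad G([2,M])\le\eta g,\qquad\P\Big(\sup_{\QQ_\kappa}\Delta^{2V}>\kappa\Big)\le\kappa .
\]
Fix any continuous boundary data $h^-,h^+$ on the two end intervals of $\g'$. Then, with probability at least $cg$, the gate $\g'$ is open and every path $\gamma$ through $\g'$ that maximizes length plus boundary data satisfies
\begin{equation}\label{eq:gain}
\Delta[s_-,s_+]-\Delta[s_-,s_0]-\Delta[s_0,s_+]\ge g/4 .
\end{equation}
\end{lemma}
\begin{proof}
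We work in the coordinates of Lemma \ref{lem:tie}. The interval $[0,1]$ of the statement will correspond to $[w,w+\varepsilon]$, for a fixed small $\varepsilon$ that is a power of $4$. Lengths in the statement are then multiplied by $\sqrt\varepsilon$.

\smallskip\emph{Step 1: Times and shears.} Choose dyadic times with
\[
-1<s_-<u<r_-<s_0<r_+<v<s_+<1,\qquad 0\notin[r_-,r_+],\qquad\gamma_1(s_0)<\min_{[s_-,s_+]}\gamma_2 .
\]
Choose a dyadic window inside each of $(s_-,u)$, $(r_-,s_0)$, $(s_0,r_+)$ and $(v,s_+)$. Let $\mathcal N$ be the event of Lemma \ref{lem:tie}(c) for these four windows and a neighborhood $\mathcal U$.

Let $a_-$ be a tent function with two corners in $(-1,s_-)$ and the third in $(u,r_-)$. Let $a_+$ be a tent function with one corner in $(r_+,v)$ and two in $(s_+,1)$. In each case $\gamma_2-\gamma_1$ is nonzero at exactly one corner. We can therefore normalize the tents so that
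\begin{equation}\label{eq:norm}
-2\int\dot a_\pm\,d(\gamma_2-\gamma_1)=1 .
\end{equation}

\smallskip\emph{Step 2: The base event.} Place a copy of $\g$ at scale $\varepsilon$ and position $w$ on a time slab $[s_0,s_0+\tau]$. Let $\LL^\circ$ be obtained from $\LL$ by deleting this slab and joining the past to the future. It is a directed landscape independent of the slab. In $\LL$, the time $r_+$ and the last two windows are understood to be shifted by $\tau$. Let $P',Q'$ be the points of $\gamma_1$ at times $r_-,r_+$. Let $\mathcal B^\circ$ be the event that $\LL^\circ\in\mathcal N$ and that the pair $(\LL^\circ(P';\cdot,s_0),\LL^\circ(\cdot,s_0;Q'))$ steers into the copy.

For each $\mathcal U$ and all small $\varepsilon$, there is a position $w$, bounded in terms of $\mathcal U$, with $\P(\mathcal B^\circ)>0$. To see this, let $\varphi$ be the conditional probability of $\mathcal N$ given the pair. Apply Lemma \ref{lem:steer} with $\delta=\P(\mathcal N)/2$ and with a Lipschitz $\psi$ such that $\E|\varphi-\psi|$ is much smaller than $c\delta$. The steering events are disjoint, so the sum in that lemma stays positive when $\psi$ is replaced by $\varphi$.

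Let $\mathcal B$ be the set of landscapes for which $\mathcal B^\circ$ occurs and the copy is open.

\smallskip\emph{Step 3: Stability.} Consider all landscapes
\begin{equation}\label{eq:family}
e^{\theta_-a_-+\theta_+a_+},\qquad e\in\mathcal B,\quad|\theta_\pm|\le3\theta_0 .
\end{equation}
Let $\theta_0\to0$, let $\mathcal U$ shrink, and let $\varepsilon\to0$ fast enough in terms of $\mathcal U$. On the open slab, $e(x,s;y,t)$ differs from the parabola by at most $C\varepsilon^{1/4}(1+|x-w|+|y-w|)^{1/4}$. So the landscapes \eqref{eq:family} converge to $e_*$, with bounded size and with bounded separation constants on the four windows. Below, $o(1)$ refers to this limit. It is uniform over \eqref{eq:family} and over the boundary data.

The gate $\g'$ has times $-1,1$ and end intervals of length $\varepsilon/4$ around $P,Q$. Once $\varepsilon$ is fixed, we choose its constant so that it is open in all the landscapes \eqref{eq:family}.

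Fix $z_*\in(\gamma_1(s_0),\gamma_2(s_0))$. Let $m_1$ and $m_2$ be the maxima of length plus boundary data over paths through $\g'$ with $\pi(s_0)\le z_*$ and with $\pi(s_0)\ge z_*$, respectively. Put $\gap=m_2-m_1$. For each fixed pair of endpoints, both classes contain a path of deficit $o(1)$. Hence $\gap=o(1)$, and every maximizer $\pi_i$ of class $i$ has deficit $o(1)$. By (C), $\pi_i$ is uniformly within $o(1)$ of $\gamma_i$. Close enough to the limit, we get three properties.
\begin{enumerate}[label=(\arabic*),leftmargin=24pt]
\item As a function of either $\theta_-$ or $\theta_+$, the gap has slopes in $[\frac12,2]$. Indeed, by \eqref{eq:shear}, each $m_i$ is convex up to a common quadratic term, with subgradient $-2\int\dot a_\pm d\pi_i+o(1)$. Now use \eqref{eq:norm}.
\item The paths $\pi_1$ and $\pi_2$ meet in the first and the fourth window. A geodesic $\sigma'$ from $P'$ to $Q'$ meets $\pi_1$ in the second and the third window. In each case the two paths have deficit $o(1)$ and are within $o(1)$ of each other, so the bound on $\Xi$ applies.
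\item A path on $[s_-,s_0]$ or on $[s_0,s_+]$, with endpoints on $\pi_2$ and deficit at most $\sqrt\varepsilon$, stays in $w+\varepsilon[2,M]$ if $M$ is large in terms of $\varepsilon$. Indeed, by (C) it is within $o(1)$ of $\gamma_2$. Moreover $w=\gamma_1(s_0)+o(1)$, because $\sigma'$ passes through the copy of $\g$.
\end{enumerate}
In (3) we used that the shears vanish between $P'$ and $Q'$, so that steering applies to $\sigma'$.

Fix $\theta_0$ so that (1)--(3) hold for all small $\mathcal U$ and $\varepsilon$. Then fix $\mathcal U$, $\varepsilon\le\theta_0^2$ and $w$ so that also $|\gap|\le\theta_0/4$ on $\mathcal B$. These choices do not depend on $V$, $g$ or $h^\pm$.

\smallskip\emph{Step 4: Tuning the gap.} Let $b=g\sqrt\varepsilon/4$, and define
\[
\mathcal O=\{e^{\theta a_-}:e\in\mathcal B,\ |\theta|\le\theta_0\},\qquad
\mathcal A=\{\LL\in\mathcal O,\ 0<\gap<b\}.
\]
Let $Z$ be the variable $Z_\g^V$ of the inserted copy. The landscape $\LL^{\theta a_-}$ has the law of $\LL$ and the same value of $Z$. By (1), for each $e\in\mathcal B$, the set of $|\theta|\le\theta_0$ giving a gap in $(0,b)$ has measure at least $b/2$. Averaging over $\theta$ gives
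\[
\P(\mathcal A,\ Z\ge g)\ge\frac b{4\theta_0}\,\P(\mathcal B^\circ)\,c_0 .
\]

Next, let $E$ be an event depending only on the window $[s_-,s_0]$. It is unchanged by the shear $a_+$. By (1), for any landscape, the set of $|\theta|\le\theta_0$ for which its shear by $\theta a_+$ lies in $\mathcal A$ has measure at most $2b$. Hence
\begin{equation}\label{eq:E}
\P(\mathcal A\cap E)\le\frac b{\theta_0}\,\P(E).
\end{equation}
Using $a_-$ instead, the same holds for events depending only on $[s_0,s_+]$.

For each of these two windows, let $E$ be the event that one of the following occurs in it, in the units of the statement: $\Delta^{2V}$ exceeds $\kappa$ somewhere on $\QQ_\kappa$, or $\Delta^{V\one_{[2,M]}}$ exceeds $g/4$ somewhere. For large $M$, Markov's inequality gives $\P(E)\le\kappa+4\sqrt M\eta$. Choose $\eta$ and $\kappa$ small. By \eqref{eq:E}, with probability at least $cg$, the event $\mathcal A$ occurs, $Z\ge g$, and neither event $E$ occurs.

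\smallskip\emph{Step 5: The gain.} On this event, a maximizer $\gamma$ is a path $\pi_2$. Replace its part between the two meetings in (2) by the corresponding part of $\pi_1$. This loses at most $\gap<b$ in length, since the reverse exchange turns $\pi_1$ into a path of class $2$. Next, replace the part between the two meetings with $\sigma'$ by $\sigma'$, which loses nothing. The new path agrees with $\gamma$ at $s_\pm$ and passes through the copy of $\g$. Using a $V$-geodesic on the slab gives $\Delta[s_-,s_+]\ge g-g/4$ in the units of the statement.

By \eqref{eq:def} and (3), the $V$-geodesics defining $\Delta[s_-,s_0]$ and $\Delta[s_0,s_+]$ stay in $[2,M]$. So each of these two quantities is at most $g/4$. This proves \eqref{eq:gain}.
\end{proof}

\subsection{Summing over scales}
\begin{proof}[Proof of Proposition \ref{prop:low}]
Apply Lemma \ref{lem:gain} to the gates of Lemma \ref{lem:G}(b), with common constants $M,\eta,\kappa$. For $I=[x,x+\ell]$, put $U(I)=x+\ell[2,M]$. Call $I$ \emph{active} if $G(U(I))\le\eta c_0G(I)$. Let $\mathcal J_n$ be the family of intervals of length $4^{-n}$ with endpoints in $\frac124^{-n}\Z$, and let $G_0=G([0,1])$.

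\smallskip\emph{Step 1: Active intervals.} We claim that, for a universal $n_0$,
\begin{equation}\label{eq:active}
\sum_{n\ge n_0}\ \sum_{I\in\mathcal J_n\text{ active}}G(I)^2\le CG_0 .
\end{equation}
It suffices to sum over the intervals to which Lemma \ref{lem:G}(b) assigns one given gate $\g$. Fix $a$ so that $2^a$ exceeds the duration of $\g'$. Divide time into cells of length $2^a8^{-n}$. At the start of each cell in $[\frac14,\frac34]$, place a copy of $\g'$ for each of these intervals $I\in\mathcal J_n$. All copies in one cell share the times $s_-,s_0,s_+$.

Let $\gamma$ be the geodesic of \eqref{eq:steer}. Define the gain of a cell to be the left side of \eqref{eq:gain} along $\gamma$; it is nonnegative. The steering events for different $I$ are disjoint. Condition on the landscape outside the time interval of the copies, and apply Lemma \ref{lem:gain} with $g=c_0G(I)$. The mean gain of a cell is then at least
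\[
c\sum_I4^{-n}\cdot G(I)\cdot2^{-n}G(I).
\]
So the mean total gain of level $n$ is at least $c\sum_IG(I)^2$.

For a fixed $a'$, all the times $s_\pm,s_0$ of level $n$ lie in $2^{-a'}8^{-n}\Z$. Let $R_n$ be the sum of $\Delta[s,t]$ over consecutive points of this grid in $[0,1]$. Choose $n_1$ with $8^{n_1}\ge2^{a+a'}$. Refining a partition can only decrease such a sum. Hence the total gain of level $n$ is at most $R_{n-n_1}-R_n$. Since $0\le R_n\le\Delta[0,1]$ and $\E\Delta[0,1]\le G_0$, summing over $n$ proves \eqref{eq:active}.

\smallskip\emph{Step 2: All intervals.} Let $\mathcal S=\sum_{n\ge0}\sum_{J\in\mathcal J_n}G(J)^2$. It is finite, because $G(J)\le\|V\|_\infty|J|$ and $V$ has compact support. We show that $\mathcal S\le CG_0$.

Fix $r$ with $4^r>2M+1$, and let $k$ be a large constant. The levels $n<n_0+(k+1)r$ contribute at most $C_kG_0$, since $G(J)^2\le G(J)\le2^nG_0$. For $J$ at a deeper level $n$, choose $J^i\in\mathcal J_{n-ir}$ containing $J$, for $1\le i\le k$. Choose also $\hat J\in\mathcal J_{n-(k+1)r}$ containing $J$ and all the intervals $U(J^i)$. By Lemma \ref{lem:G}(a), $G(J)\le CG(J^i)$. So by \eqref{eq:active}, the intervals $J$ for which some $J^i$ is active contribute at most $C_kG_0$.

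Suppose that no $J^i$ is active. If $x$ is the left endpoint of $J$, then $U(J^i)\subset x+|J^i|[1,M]$. These intervals satisfy the hypothesis of Lemma \ref{lem:G}(a) with $\theta=1/(2M)$. Therefore
\[
G(\hat J)\ge c\sum_{i=1}^kG(U(J^i))\ge c\sum_{i=1}^kG(J^i)\ge ck\,G(J),
\]
with $c$ independent of $k$. The intervals $J$ sharing the same $\hat J$ split into four separated families, so their values $G(J)$ sum to at most $CG(\hat J)$. The intervals with no active $J^i$ thus contribute at most
\[
\frac Ck\sum_{\hat J}G(\hat J)^2\le\frac Ck\,\mathcal S .
\]
Taking $k$ large gives $\mathcal S\le CG_0$.

\smallskip\emph{Step 3: The Carleson condition.} For each $4$-adic $I\subset[0,1]$, the potential $V\one_I$ rescaled to $[0,1]$ is again $\kappa$-small. Step 2 and Lemma \ref{lem:G}(c) give
\[
\mu(I):=V(I)+\sum_{J\subset I}G(J)^2\le CG(I),
\]
with the sum over $4$-adic $J$. Consequently $\sum_{J\subset I}\mu(J)^2\le C^2\mu(I)$.

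We may regard $\mu$ as a measure on the disjoint union of $[0,1]$ and the set of its $4$-adic subintervals. It has density $V$ on the first part and mass $G(J)^2$ at the point $J$. Then $\mu(I)$ is the measure of $I\cup\{J:J\subset I\}$, and these sets form a tree. Apply \eqref{eq:CET} with $f$ the indicator of $I$ in the first part. This gives $\sum_{J\subset I}V(J)^2\le4C^2V(I)$, as required.
\end{proof}

\appendix
\section{Two facts on Brownian profiles}
\begin{lemma}\label{lem:arms}
Let $h^\pm$ be independent two-sided Brownian motions on $[-H,H]$ vanishing at $0$, where $H\ge1$. Put $h=h^-+h^+$ and $O=\sup_x(|h^-(x)|+|h^+(x)|)/(1+|x|)$. For $u\ge1$ and $v\ge0$,
\[
\P(\max h\le u,\ O\ge v)\le Cu^2e^{-cv^2}/H .
\]
\end{lemma}
\begin{proof}
For $v\le1$, apply the reflection principle on both sides of $0$. Let $v>1$. If $O\ge v$, there is $R\in\{1,2,4,\dots\}$ such that $|h^-|+|h^+|$ reaches $vR/2$ on $[-R,R]$. This has probability at most $Ce^{-cv^2R}$, which suffices when $R>H/2$. When $R\le H/2$, condition on the paths on $[-R,R]$. The conditional probability that $\max h\le u$ is at most $C(u+|h(R)|)(u+|h(-R)|)/H$. By Cauchy--Schwarz, this $R$ contributes at most $C(u^2+R)e^{-cv^2R}/H$. Now sum over $R$.
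\end{proof}

\begin{lemma}\label{lem:tight}
Let $h^\pm$ be as in Lemma \ref{lem:steer}, let $z$ maximize $h^-+h^+$, and put $h^\pm_\ell(x)=\ell^{-1/2}(h^\pm(z+\ell x)-h^\pm(z))$. For fixed $\tau,K>0$, the variables
\[
\sup_{x,y}\Big[h^-_\ell(x)+h^+_\ell(y)-\frac{(x-y)^2}\tau+K(3+|x|+|y|)^{1/4}\Big],\qquad\sup_{|x|\le K}\big(|h^-_\ell(x)|+|h^+_\ell(x)|\big)
\]
are tight as $\ell\to0$, uniformly in the positions and durations.
\end{lemma}
\begin{proof}
By (F1), the profiles decay parabolically. So for large $M$, with high probability $|z|<M$, and every pair $(x,y)$ with $z+\ell x$ or $z+\ell y$ outside $[-M,M]$ gives a negative value in the first supremum. On $[-M,M]$, (F2) lets us replace $h^\pm$ by Brownian motions.

Their sum and difference are then independent. Seen from $z$, the difference is a two-sided Brownian motion. Given $z$, the sum is the negative of two independent meanders \cite{Den84}, and a meander is absolutely continuous with respect to the three-dimensional Bessel process \cite{Imh84}. It therefore suffices to treat Bessel and Brownian processes on the whole line. For these, the laws of the two variables do not depend on $\ell$.

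Both variables are a.s.\ finite. Indeed, the sum is at most $-|x|^{1/3}$ for large $|x|$. Also $|h^+(y)-h^+(x)|\le A(1+|x|)^{1/8}(1+|x-y|)$ for a finite random $A$. After maximizing over $y$, the remaining terms are $O((1+|x|)^{1/4})$.
\end{proof}

\section{Separation of disjoint paths: Proof of Lemma \ref{lem:sep}}\label{app:sep}
Fix a time window of length $T$ and write $\LL(x;y)$ for the landscape across it. For $x\le x'$ and $y\le y'$, let $\LL_2(x,x';y,y')$ be the largest total length of two paths, from $x$ to $y$ and from $x'$ to $y'$, that are disjoint at interior times. We use two results of Dauvergne and Zhang \cite{DZ21}.

First, add the parabolas $(x-y)^2/T$ and $(x'-y')^2/T$ to $\LL_2$, and the first of them to $\LL$. The resulting fields have sub-Gaussian increments of order $d^{1/2}$ between arguments at small distance $d$, uniformly in the location \cite[Lemma 5.6]{DZ21}. By Kolmogorov's criterion, there is a tame $\Theta$ such that these increments are at most $\Theta R^{1/5}d^{0.49}$ for arguments in $[-2R,2R]$, for all $R\ge1$ and $d\le1$.

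Second, $D(x,y)=2\LL(x;y)-\LL_2(x,x;y,y)$ has the law of $T^{1/3}$ times the gap between the top two points of the Airy point process \cite[Corollary 1.9]{DZ21}. The Airy kernel is the inner product of the functions $\operatorname{Ai}(a+\cdot)$ in $L^2(0,\infty)$. So its two-point function is at most $CL^2(a-a')^2$ on $[-L,L]^2$. Taking $L=\log^2(1/\epsilon)$ and using the Tracy--Widom tails, we get
\begin{equation}\label{eq:airygap}
\P(D(x,y)\le\epsilon)\le C\epsilon^{5/2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:sep}]
Fix a large power of two $m$, and divide $\TT$ into $m$ equal windows. Let $b$ be so large that the division points lie in $b^{-1}\Z$. Outside an event of probability at most $C_{m,k}b^{-k}$, for any $k$, we have $\Theta\le b^{1/5}$ in each window.

Suppose that this bound holds but $\Xi(\TT)>b$. Then for some $R$, with $r=(bR)^{-10}$, there are two disjoint paths in $[-R,R]$ with deficits at most $r$ that are within $r$ of each other at all division points. Round their positions there to points $x_0,\dots,x_m\in r\Z\cap[-2R,2R]$. In each window, $\LL_2$ at the endpoints of the two paths is within $2r$ of the sum of the two values of $\LL$. The parabolas cancel in this difference. Hence in the $i$-th window
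\[
D(x_{i-1},x_i)\le2r+C(bR)^{1/5}r^{0.49}\le Cr^{0.47}.
\]
The windows are independent. By \eqref{eq:airygap} and $R\le r^{-0.1}$, the probability that such points exist is at most
\[
C_m(R/r)^{m+1}r^{1.17m}\le C_mr^{0.07m-1.1}.
\]
Sum over $R$. Since $m$ is arbitrary, $\P(\Xi(\TT)>b)$ decays faster than every power of $b$.
\end{proof}

\end{document}
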